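\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ctr}[1]{\mathbin{\lrcorner_{#1}}}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Fact}{Fact}[section]

\title[Higher eigenvalue bounds]
{Higher eigenvalue bounds for the Dirichlet Laplacian in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$ be bounded and open, and let $S_1$ be a ball with the same first Dirichlet eigenvalue. For all sufficiently large $n$ we prove that $\lambda_{n+2}(\Omega)\le\lambda_{n+2}(S_1)$. This settles, in large dimensions, the conjecture that the ball maximizes $\lambda_{n+2}/\lambda_1$.

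We obtain the same sharp bound at the first index of each fixed angular momentum, and we show that the ball is not optimal at an index which repeats the preceding eigenvalue.
\end{abstract}
\maketitle

\section{Introduction}\label{SecIntro}

Ashbaugh and Benguria \cite{AB92} proved the conjecture of Payne, P\'olya and Weinberger \cite{PPW} that the ball maximizes the ratio $\lambda_2/\lambda_1$ of Dirichlet eigenvalues. The next distinct eigenvalue of the ball in $\R^n$ is $\lambda_{n+2}$, and it has long been conjectured that the ball maximizes $\lambda_{n+2}/\lambda_1$ as well. We refer to \cite{A} and \cite[Chapter 6]{H} for this problem, and to \cite{O} for numerical evidence in the plane. Here we prove the conjecture in large dimensions, together with its analogues for higher angular momenta.

Write $\HH_i$ for the space of homogeneous harmonic polynomials of degree $i$ on $\R^n$, and $j_{p,k}$ for the $k$-th positive zero of the Bessel function $J_p$. Put
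$$p=\frac n2-1,\qquad N=N(n,\ell)=\dim\HH_0+\dots+\dim\HH_{\ell-1}.$$

\begin{Theorem}[Sharp bounds for higher eigenvalues]\label{ThmMain}
For every integer $\ell\ge2$ there is a number $n_0(\ell)$ with the following property. Let $n\ge n_0(\ell)$, let $\Omega\subset\R^n$ be bounded and open, and let $S_1$ be a ball with $\lambda_1(S_1)=\lambda_1(\Omega)$. Then
\begin{equation}\label{EqMain}
\lambda_{N+1}(\Omega)\le\lambda_{N+1}(S_1)=\frac{j_{p+\ell,1}^2}{j_{p,1}^2}\,\lambda_1(\Omega).
\end{equation}
For connected $\Omega$, equality holds if and only if $\Omega$ is a ball from which a set of capacity zero, possibly empty, has been removed.
\end{Theorem}

Since $N(n,2)=n+1$, the case $\ell=2$ is the conjectured inequality
\begin{equation}\label{EqConj}
\frac{\lambda_{n+2}(\Omega)}{\lambda_1(\Omega)}\le\frac{j_{n/2+1,1}^2}{j_{n/2-1,1}^2}.
\end{equation}
We stress that the proof requires large $n$. The threshold $n_0(\ell)$ is effective, but we have not computed it. Inequality \eqref{EqConj} remains open in low dimensions, in particular in the plane.

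To our knowledge, the supremum of $\lambda_k/\lambda_1$ was not previously known for any $k\ge3$ in any dimension $n\ge2$. The universal inequalities of \cite{AB93} and of Yang (see \cite{CY}) give $\lambda_{n+2}/\lambda_1\le1+8/n+O(n^{-2})$, whereas the right side of \eqref{EqConj} lies below $1+8/n$ by an amount of order $n^{-5/3}$. Recent work has settled the reciprocal-gap conjecture for $\lambda_2,\dots,\lambda_{n+1}$ \cite{LTZ}, the sharp bound for $\lambda_5/\lambda_4$ \cite{SZ}, and the bound for all consecutive ratios in the plane \cite{HSZZ}. Another higher-index extension recorded by Ashbaugh has turned out to be false \cite{HTZ}. None of these results determines a ratio $\lambda_k/\lambda_1$ with $k\ge3$.

The choice of indices in Theorem \ref{ThmMain} is forced, as the following elementary complement shows.

\begin{Theorem}[Repeated eigenvalues]\label{ThmRepeated}
Let $B\subset\R^n$ be a ball, $n\ge2$, and suppose that $\lambda_{k-1}(B)=\lambda_k(B)$. Then $B$ does not maximize $\lambda_k/\lambda_1$, even among smooth domains close to it.
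\end{Theorem}

Our starting point is the method of \cite{AB92}, as presented by Benguria and Linde \cite{BL}. One multiplies the ground state of $\Omega$ by a quotient of radial eigenfunctions of $S_1$, continued as a constant outside $S_1$. One then sums the gap inequality over a basis of spherical harmonics and compares with the ball, using the monotonicity of the quotient. We do this with harmonics of degree $\ell$. Such harmonics were used for universal inequalities by Ashbaugh and Hermi \cite{AH}.

The obstacle is orthogonality. The center of mass argument supplies $n$ conditions, while our trial functions would need about $n^{2\ell-1}$. We give up exact orthogonality and estimate what this costs. The comparison with the ball has a positive remainder, and we show that in large dimensions the remainder exceeds the cost.

The article is organized as follows. Sections \ref{SecPrelim} and \ref{SecBall} collect the notation and the facts about balls. Section \ref{SecRepeated} proves Theorem \ref{ThmRepeated}. Section \ref{SecProof} derives Theorem \ref{ThmMain} from four lemmas, whose proofs occupy the remaining sections. These concern the monotonicity of the quotient, the remainder, the moments of the ground state, and a lower bound for $\lambda_2-\lambda_1$. The origins of the auxiliary tools are indicated where they are used.

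\section{Preliminaries about ground states and harmonic polynomials}\label{SecPrelim}

Except in Section \ref{SecRepeated}, the integer $\ell\ge2$ is fixed and $n$ is large in terms of $\ell$. The positive constants $c$ and $C$ depend only on $\ell$, and all degrees are at most $2\ell$. We write $r=|x|$, and $\|\cdot\|$ is the norm of $L^2(\R^n)$.

Let $u\ge0$ be a normalized first eigenfunction of a bounded open set, extended by zero. Put
$$\E f=\int fu^2\,dx,\qquad \|f\|_k=(\E|f|^k)^{1/k}.$$
For locally Lipschitz $f$ we have $fu\in H^1_0$, and the eigenvalue equation gives
$$\int|\nabla(fu)|^2\,dx-\lambda_1\int f^2u^2\,dx=\E|\nabla f|^2.$$
The min-max principle therefore has two consequences.
\begin{itemize}
\item[(G)] If $\E|\nabla f|^2-\tau\,\E f^2$ is negative definite on a space of dimension $k$, then $\lambda_k<\lambda_1+\tau$.
\item[(P)] If $\lambda_2-\lambda_1\ge1/\Pi$, then $\Var f\le\Pi\,\E|\nabla f|^2$, where $\Var f=\E(f-\E f)^2$.
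\end{itemize}
Applying (P) to $|f-\E f|^k$ for $k=1,2,\dots$ gives the usual concentration bound (compare \cite{GM}):
\begin{equation}\label{EqConc}
\|f-\E f\|_k\le C(k,\Pi)\qquad\text{if }|\nabla f|\le1.
\end{equation}
The vector field $\alpha=-2\nabla u/u$, defined where $u>0$, satisfies
\begin{equation}\label{EqScore}
\E|\alpha|^2=4\lambda_1,\qquad \E[\alpha f]=\E\nabla f.
\end{equation}

A symmetric tensor $T$ of order $m$ is identified with the polynomial $T(x)=\langle T,x^{\otimes m}\rangle$, and $|T|$ is its Hilbert--Schmidt norm. Then $\HH_m$ is the space of traceless symmetric tensors, and $\dim\HH_m=(1+O(1/n))\,n^m/m!$. We write $M^\circ$ for the orthogonal projection of a tensor $M$ onto $\HH_m$, and $S\ctr sT$ for the contraction of $S$ and $T$ in $s$ indices. For $T\in\HH_m$, the mean of $T^2$ over the unit sphere is $\gamma_m|T|^2$, where
$$\gamma_m=\frac{m!}{n(n+2)\cdots(n+2m-2)}.$$
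If $T$ runs through an orthonormal basis of $\HH_\ell$, then $\sum_TT(x)^2=\gamma_\ell\dim\HH_\ell\cdot r^{2\ell}$.

\begin{Lemma}\label{LemProduct}
Let $S\in\HH_i$ and $T\in\HH_{i'}$ with $i\le i'$. Writing $m=i+i'-2s$, we have
$$ST=\sum_{s=0}^ir^{2s}H_s,\qquad \nabla S\cdot\nabla T=\sum_{s=0}^is(n+2m+2s-2)\,r^{2s-2}H_s,$$
where $H_s=\beta_sn^{-s}(S\ctr sT)^\circ\in\HH_m$. The numbers $\beta_s\in(0,C]$ do not depend on $S$ and $T$. For $M\in\HH_m$, the bilinear form $(S,T)\mapsto\langle M,S\ctr sT\rangle$ has operator norm at most $|M|$ and Hilbert--Schmidt norm at most $n^{s/2}|M|$.
\end{Lemma}

\begin{proof}
Expand $ST$ in harmonic polynomials. For $H\in\HH_m$ we have
$$\Delta(r^{2s}H)=2s(n+2m+2s-2)\,r^{2s-2}H.$$
Together with $\Delta(ST)=2\nabla S\cdot\nabla T$, this gives the second expansion. Since $S$ and $T$ are harmonic, $\Delta^s(ST)$ vanishes for $s>i$, and for $s\le i$ it equals
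$$2^s\,\frac{i!}{(i-s)!}\,\frac{i'!}{(i'-s)!}\,(S\ctr sT)(x).$$
On the other hand, the harmonic part of $\Delta^s(ST)$ is $\prod_{k=1}^s2k(n+2m+2k-2)\,H_s$. Comparing the two expressions gives $H_s$.

The operator bound follows from $|S\ctr sT|\le|S||T|$. Up to the order of the indices, the form is represented by the tensor $M\otimes I^{\otimes s}$, whose norm is $n^{s/2}|M|$.
\end{proof}

\section{Identifying the low Dirichlet eigenvalues on balls}\label{SecBall}

A ball of radius $R$ has the eigenvalues $j_{p+i,k}^2/R^2$, for $i\ge0$ and $k\ge1$, each counted $\dim\HH_i$ times. Since \eqref{EqMain} is invariant under scaling, we normalize
$$\lambda_1(\Omega)=\lambda_1(S_1)=\frac n4,\qquad R=\frac{2j_{p,1}}{\sqrt n},$$
and we set
$$\epsilon=\frac{j_{p+\ell,1}^2-j_{p,1}^2}{R^2},\qquad \Lambda=\ell(\ell+n-2).$$

\begin{Lemma}\label{LemBall}
For large $n$ we have $\lambda_{N+1}(S_1)=\lambda_1(S_1)+\epsilon$. Moreover,
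$$R^2=n+O(n^{1/3}),\qquad \epsilon=\ell+O(n^{-2/3}),\qquad \epsilon-\frac{\Lambda}{R^2}\ge c\,n^{-2/3}.$$
\end{Lemma}

\begin{proof}
For fixed $k$ and $p\to\infty$,
\begin{equation}\label{EqOlver}
j_{p,k}=p+a_kp^{1/3}+a_k'p^{-1/3}+O(p^{-1}),\qquad 0<a_1<a_2;
\end{equation}
see \cite[\S10.21(vii)]{DLMF}. Hence $j_{p+\ell,1}<j_{p,2}$ for large $n$. As the zeros increase with the order, the eigenvalues below $j_{p+\ell,1}^2/R^2$ are exactly those with $k=1$ and $i<\ell$. There are $N$ of them. From \eqref{EqOlver} we also get
$$j_{p+\ell,1}^2-j_{p,1}^2=2\ell p+\tfrac83\,\ell a_1p^{1/3}+O(1).$$
Since $\Lambda=2\ell p+\ell^2$, the estimates follow.
\end{proof}

For $r\le R$ let
$$z(r)=r^{-p}J_p(j_{p,1}r/R),\qquad z_\ell(r)=r^{-p}J_{p+\ell}(j_{p+\ell,1}r/R).$$
Define $g$ on $[0,R]$ as the multiple of $z_\ell/z$ with $g(R)=1$, and put $g=1$ for $r>R$. The radial eigenvalue equations give
\begin{equation}\label{EqODE}
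g''+\Bigl(\frac{n-1}r+2\,\frac{z'}z\Bigr)g'=\Bigl(\frac\Lambda{r^2}-\epsilon\Bigr)g\qquad(0<r<R).
\end{equation}
Finally, let $\chi(r)=(R/r)^\ell g(r)$. Our trial functions are $\chi T$ with $T\in\HH_\ell$.

\section{Proof of Theorem \ref{ThmRepeated}}\label{SecRepeated}

Let $k_0<k$ be the first index with $\lambda_{k_0}(B)=\lambda_k(B)$, and let $(u_a)$ be an orthonormal basis of the eigenspace. Deform $B$ with a smooth normal velocity $V$. By Hadamard's formula for a multiple eigenvalue \cite[\S2.5]{H}, the right derivatives of $\lambda_{k_0},\lambda_{k_0+1},\dots$ are the increasingly ordered eigenvalues of the matrix
$$\Bigl(-\int_{\partial B}V\,\partial_\nu u_a\,\partial_\nu u_b\Bigr)_{a,b}.$$
Let $V\ge0$ have integral one and concentrate at a boundary point. The matrix then tends to a negative semidefinite matrix of rank at most one, so the derivative of $\lambda_k$ tends to zero. The derivative of $\lambda_1$ is a fixed negative number. Thus $\lambda_k/\lambda_1$ has a positive right derivative for suitable $V$. \qed

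\section{Proof of Theorem \ref{ThmMain}}\label{SecProof}

We assume that
\begin{equation}\label{EqAssume}
\lambda_{N+1}(\Omega)\ge\lambda_1(\Omega)+\epsilon,
\end{equation}
and we will show that the ground state $u$ of $\Omega$ is the ground state of a ball. Place the origin, and the center of $S_1$, at the center of mass of $u^2$, so that $\E x=0$. Let
$$q(f,f')=\E[\nabla f\cdot\nabla f'-\epsilon ff'],\qquad q(f)=q(f,f).$$
By (G) and \eqref{EqAssume}, \emph{the form $q$ is not negative definite on any space of dimension $N+1$.} Summation over an orthonormal basis of $\HH_\ell$ gives
\begin{equation}\label{EqTrace}
\sum_Tq(\chi T)=-\omega F,\qquad F=\E\Bigl[\Bigl(\epsilon-\frac\Lambda{r^2}\Bigr)g^2-g'^2\Bigr],
\end{equation}
where $\omega=\gamma_\ell\dim\HH_\ell\cdot R^{2\ell}\ge cn^\ell$.

Let $\bar u(r)$ be the spherical mean of $u$, and put $v=u-\bar u$. Then $\|v\|\le1$. We also need the quantities
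$$\eta=\E r^2-n,\qquad M_i=(\E x^{\otimes i})^\circ,\qquad A_m=\sum_{i=0}^m|M_i|^2,$$
for which $M_0=1$ and $M_1=0$. The following four lemmas are proved in Sections \ref{SecMono}--\ref{SecGap}.

\begin{Lemma}[Monotonicity of $g$]\label{LemMono}
On $[0,R]$ the function $g$ is strictly increasing and satisfies $g\ge(r/R)^\ell$, and $g'(R)=0$. For all $r>0$,
$$0<\chi\le C,\qquad |\chi'|\le C\min(r/R^2,\,1/R).$$
\end{Lemma}

\begin{Lemma}[Properties of $F$]\label{LemF}
We have
\begin{equation}\label{EqIdentity}
F=\int_{r<R}(1-g^2)\,z^2\Bigl|\nabla\frac uz\Bigr|^2dx+\int_{r>R}\Bigl(\epsilon-\frac\Lambda{r^2}\Bigr)u^2\,dx,
\end{equation}
and $\|v\|^2\le CnF$.
\end{Lemma}

\begin{Lemma}[Moments]\label{LemMoments}
Suppose that \textup{(P)} holds with $\Pi=16$. Then $0\le\eta\le Cn$ and
\begin{equation}\label{EqMom1}
A_m\le C(1+\eta)^{\lfloor m/2\rfloor},\qquad \E T^2\le CA_m|T|^2\quad(T\in\HH_m).
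\end{equation}
For any orthonormal $T_1,\dots,T_b\in\HH_\ell$,
\begin{equation}\label{EqMom2}
\sum_{a=1}^b\E T_a^2\le C\bigl(b+n^{\ell-2}(1+\eta)\bigr).
\end{equation}
\end{Lemma}

\begin{Lemma}[The first gap]\label{LemGap}
Assumption \eqref{EqAssume} implies $\lambda_2(\Omega)-\lambda_1(\Omega)\ge1/16$.
\end{Lemma}

Thus (P), \eqref{EqConc} and Lemma \ref{LemMoments} are available with $\Pi=16$. We first show that $u^2$ is concentrated near $\partial S_1$.

\begin{Fact}\label{FactShell}
We have $\eta\le C\sqrt n$, and $\|r-R\|_k\le C(k,\ell)$ for every $k$.
\end{Fact}

\begin{proof}
The form $T\mapsto q(\chi T)$ on $\HH_\ell$ has at most $N$ negative eigenvalues, and $q(\chi T)\ge-C\,\E T^2$. By \eqref{EqMom2} its trace is at least $-Cn^{\ell-1}$. Hence $F\le C/n$.

For $r\ge R+1$ we have $\epsilon-\Lambda/r^2\ge cn^{-1/2}$. By \eqref{EqIdentity}, the region $\{r\ge R+1\}$ therefore has $u^2$-mass at most $Cn^{-1/2}$. Since $\Var r\le16$, it follows that $\E r\le R+C$. In the other direction, $(\E r)^2\ge n+\eta-16\ge n-16$. As $R=\sqrt n+O(1)$, we obtain $|\E r-R|\le C$. Both claims now follow from \eqref{EqConc}.
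\end{proof}

Call a radial function $w$ \emph{admissible} if $|w|\le C(1+r/R)^{2\ell}$ and $\|w-w_0\|_4\le Cn^{-1/2}$ for some constant $w_0$.

\begin{Fact}\label{FactWeights}
Let $w$ be admissible, $1\le m\le2\ell$, and $M=(\E[w\,x^{\otimes m}])^\circ$. Then
$$|M|^2\le CA_m\|v\|^2.$$
For $m=1$ we even have $|M|^2\le Cn^{-1}\|v\|^2$.
\end{Fact}

\begin{proof}
Let $T\in\HH_m$ with $|T|=1$. Since $T$ has spherical mean zero and $u^2-\bar u^2=v(u+\bar u)$,
$$|\langle M,T\rangle|=|\E[wT]|\le\|v\|\,\bigl(\|wTu\|+\|wT\bar u\|\bigr).$$
The spherical mean of $u^2$ is at least $\bar u^2$, so $\|wT\bar u\|^2\le\gamma_m\E[w^2r^{2m}]\le C$. In $\|wTu\|^2$, the region $r\le2R$ contributes at most $C\,\E T^2\le CA_m$. The region $r>2R$ contributes at most $C$, by $|T(x)|\le r^m$ and Fact \ref{FactShell} with $k$ large.

If $m=1$, the condition $\E x=0$ allows us to replace $w$ by $w-w_0$. By \eqref{EqConc} and Fact \ref{FactShell},
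\begin{align*}
\|(w-w_0)Tu\|^2&\le\|w-w_0\|_4^2\,\|T\|_4^2\le C/n,\\
\|(w-w_0)T\bar u\|^2&\le n^{-1}\|w-w_0\|_4^2\,\|r\|_4^2\le C/n.\qedhere
\end{align*}
\end{proof}

Let $\VV=\HH_0\oplus\dots\oplus\HH_{\ell-1}$, an orthogonal sum of dimension $N$. Define the mixed form
$$q_2(S,T)=q(S,\chi T),\qquad S\in\VV,\quad T\in\HH_\ell.$$

\begin{Fact}\label{FactBlocks}
On $\VV$ we can write $q=q_0+q_1$, where $q_0(S)\le-\frac12|S|^2$ and
\begin{gather}
\|q_1\|_{\HS}^2+\|q_2\|_{\HS}^2\le Cn^{\ell-3/2}\|v\|^2,\label{EqHS}\\
\|q_1\|_{\mathrm{op}}^2\le CA_{2\ell}\|v\|^2.\label{EqOp}
\end{gather}
\end{Fact}

\begin{proof}
Let $S\in\HH_i$ and $T\in\HH_{i'}$ with $i<\ell$ and $i\le i'\le\ell$. Put $\phi=\chi$ if $i'=\ell$, and $\phi=1$ otherwise. We have
$$\nabla S\cdot\nabla(\phi T)=\phi\,\nabla S\cdot\nabla T+i\,\frac{\phi'}r\,ST.$$
So Lemma \ref{LemProduct} gives, with $m=i+i'-2s$,
\begin{equation}\label{EqExpand}
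q(S,\phi T)=\sum_{s=0}^i\beta_s\bigl\langle(\E[w_s\,x^{\otimes m}])^\circ,\,S\ctr sT\bigr\rangle,
\end{equation}
where
$$w_s=n^{-s}\Bigl[s(n+2m+2s-2)\,r^{2s-2}\phi+\Bigl(i\,\frac{\phi'}r-\epsilon\phi\Bigr)r^{2s}\Bigr].$$
Lemma \ref{LemMono} gives $|\phi-1|\le C|r-R|/R$ and $|\phi'/r|\le C/n$. By Lemma \ref{LemBall} and Fact \ref{FactShell}, the function $w_s$ is therefore admissible, with the constant $s-\ell$ in the role of $w_0$.

A term with $m=0$ occurs only for $s=i=i'<\ell$. In that case the harmonic $H_i$ of Lemma \ref{LemProduct} is the mean of $ST$ over the unit sphere, so the term equals
$$n^i\gamma_i\,\E w_i\,\langle S,T\rangle=i!\,\bigl(i-\ell+O(n^{-1/2})\bigr)\langle S,T\rangle.$$
These terms form $q_0$. All the other terms on $\VV$ form $q_1$.

Consider a term of \eqref{EqExpand} with $m\ge1$, and let $M$ be the tensor in it. Its operator norm is at most $C|M|$, so Fact \ref{FactWeights} gives \eqref{EqOp}. Its squared Hilbert--Schmidt norm is at most $Cn^s|M|^2$. Since $2s+m\le2\ell-1$, we have $s+\lfloor m/2\rfloor\le\ell-1$. If $m\ge2$, then \eqref{EqMom1} and Facts \ref{FactShell} and \ref{FactWeights} yield
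$$n^s|M|^2\le Cn^{s+\lfloor m/2\rfloor/2}\|v\|^2\le Cn^{\ell-3/2}\|v\|^2.$$
If $m=1$, then $n^s|M|^2\le Cn^{\ell-2}\|v\|^2$. The number of terms depends only on $\ell$, and \eqref{EqHS} follows.
\end{proof}

We can now correct the trial functions. Let $\VV'\subset\VV$ be spanned by the eigenvectors of $q_1$ whose eigenvalues are at most $1/4$, and let $b$ be its codimension. Then $q(S)\le-\frac14|S|^2$ on $\VV'$, and
$$b\le16\|q_1\|_{\HS}^2\le Cn^{\ell-3/2}.$$
For $T\in\HH_\ell$ let $S_T\in\VV'$ be the unique element for which $\chi T-S_T$ is $q$-orthogonal to $\VV'$. Define the quadratic form
$$Q(T)=q(\chi T-S_T)=q(\chi T)-q(S_T).$$
We have $0\le-q(S_T)\le4|q_2(\cdot,T)|^2$. Hence \eqref{EqTrace}, \eqref{EqHS} and Lemma \ref{LemF} give
\begin{equation}\label{EqUpper}
\operatorname{tr}Q\le-\omega F+Cn^{\ell-3/2}\|v\|^2\le-\omega F+Cn^{\ell-1/2}F\le-cn^\ell F.
\end{equation}

The form $Q$ has at most $b$ negative eigenvalues. Otherwise we could add $b+1$ negative directions to $\VV'$, and $q$ would be negative definite on a space of dimension $N+1$. Also $Q(T)\ge q(\chi T)\ge-C\,\E T^2$. Applying \eqref{EqMom2} to the negative eigenvectors, we find
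\begin{equation}\label{EqLower}
\operatorname{tr}Q\ge-Cn^{\ell-3/2},\qquad\text{and}\qquad \operatorname{tr}Q\ge0\quad\text{if }b=0.
\end{equation}

We use \eqref{EqUpper} and \eqref{EqLower} twice. First, they show that $F\le Cn^{-3/2}$, so that $\|v\|^2\le Cn^{-1/2}$ by Lemma \ref{LemF}. Fact \ref{FactWeights} with $w=1$ then gives
$$A_{2\ell}\le1+Cn^{-1/2}A_{2\ell},$$
and hence $A_{2\ell}\le2$. By \eqref{EqOp} we get $\|q_1\|_{\mathrm{op}}<1/4$, which means that $b=0$. Now the second use of \eqref{EqUpper} and \eqref{EqLower} gives $F\le0$.

By \eqref{EqIdentity}, the function $u$ vanishes outside $S_1$ and is a positive multiple of $z$ inside. Since $u\in H^1_0(\Omega)$, the set $S_1\setminus\Omega$ has capacity zero, and so $H^1_0(S_1)\subset H^1_0(\Omega)$. Therefore
$$\lambda_{N+1}(\Omega)\le\lambda_{N+1}(S_1)=\lambda_1(\Omega)+\epsilon.$$
Thus \eqref{EqAssume} can hold only with equality, which proves \eqref{EqMain}. If equality holds and $\Omega$ is connected, then $u>0$ in $\Omega$ and hence $\Omega\subset S_1$. Conversely, removing a set of capacity zero does not change the spectrum. \qed

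\section{A monotonicity lemma}\label{SecMono}

We prove Lemma \ref{LemMono} by means of the product formula for Bessel functions, as was done for $\ell=1$ in \cite{AB92}. Put
$$t=\frac{r^2}{R^2},\qquad \xi_k=\frac{j_{p,k}^2}{j_{p,1}^2},\qquad \tilde\xi_k=\frac{j_{p+\ell,k}^2}{j_{p+\ell,1}^2}.$$
The factors belonging to the first zeros cancel, so that
$$\chi(r)=\chi(0)\prod_{k\ge2}\frac{1-t/\tilde\xi_k}{1-t/\xi_k}\qquad(0\le r\le R).$$
In particular, $z_\ell/z$ is analytic and positive at $R$. Since $z'/z$ has a pole there, \eqref{EqODE} forces $g'(R)=0$.

Watson's formula \cite[\S15.6]{W} states that
$$\frac{d}{dp}\log j_{p,k}=2\int_0^\infty K_0(2j_{p,k}\sinh\tau)\,e^{-2p\tau}\,d\tau.$$
Because $K_0$ is decreasing, $j_{p,k}/j_{p,1}$ decreases with $p$. Thus $1<\tilde\xi_k<\xi_k$ for $k\ge2$. In the formula
$$-\frac{r\chi'}\chi=2t\sum_{k\ge2}\frac{\xi_k-\tilde\xi_k}{(\xi_k-t)(\tilde\xi_k-t)}$$
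the sum is therefore positive and increasing in $t$. At $t=1$ the left side equals $\ell$, since $g'(R)=0$. Consequently
$$0\le-\frac{r\chi'}\chi\le\ell\,\frac{r^2}{R^2}\qquad(0<r\le R).$$
It follows that $rg'/g\ge\ell(1-t)>0$ for $r<R$. Integrating from $r$ to $R$ gives $1\le\chi\le e^{\ell/2}$, and the bound on $\chi'$ follows. For $r>R$ the assertions are clear from $\chi=(R/r)^\ell$. \qed

\section{Analysis of the functional $F$}\label{SecF}

This section proves Lemma \ref{LemF}. The inequality $F\ge0$ takes the place of Chiti's comparison argument in \cite{AB92,BL}. We need its remainder, so we use the classical ground state substitution with a weight instead of rearrangement. An energy identity for the trial function with $\ell=1$ is also a tool in \cite{SZ}.

Let $h=1-g^2$ and $Z=\nabla z/z$. By Lemma \ref{LemMono}, the function $h$ is of class $C^{1,1}$, is positive in $S_1$, and vanishes outside. The field $hZ$, extended by zero, is Lipschitz. In $S_1$ we have $\operatorname{div}Z=-\lambda_1-|Z|^2$. Testing the equation of $u$ with $hu$ gives
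$$\int h\bigl(|\nabla u|^2-\lambda_1u^2\bigr)\,dx=\frac12\int u^2\Delta h\,dx.$$
Expanding the square and integrating by parts, we obtain
\begin{align*}
\int_{S_1}h\,|\nabla u-uZ|^2\,dx
&=\int_{S_1}\Bigl(h|\nabla u|^2+(\nabla h\cdot Z-\lambda_1h)u^2\Bigr)dx\\
&=\int_{S_1}\Bigl(\frac12\Delta h+\nabla h\cdot Z\Bigr)u^2\,dx.
\end{align*}
By \eqref{EqODE}, the last bracket equals $(\epsilon-\Lambda/r^2)g^2-g'^2$. This proves \eqref{EqIdentity}.

The right side of \eqref{EqIdentity} is the sum of the corresponding expressions for $\bar u$ and for $v$, both of which are nonnegative. The Poincar\'e inequality on the unit sphere thus gives
\begin{equation}\label{EqSplit}
F\ge\int_{r<R}h\Bigl[z^2\Bigl(\partial_r\frac vz\Bigr)^2+\frac{n-1}{r^2}\,v^2\Bigr]dx+cn^{-2/3}\int_{r>R}v^2\,dx.
\end{equation}
It remains to deal with the vanishing of $h$ at $r=R$.

\begin{Fact}\label{FactLayer}
Let $\delta=R-r$ and $\zeta=r^{(n-1)/2}z$. There is $c_0>0$ such that, for $0<\delta\le L:=c_0n^{-1/6}$,
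$$\frac12\le\frac{\zeta}{\delta\,|\zeta'(R)|}\le2\qquad\text{and}\qquad h\ge cn^{-2/3}\delta^2.$$
\end{Fact}

\begin{proof}
We have $\zeta(R)=0$ and
$$\zeta''=-\Bigl(\frac{j_{p,1}^2}{R^2}-\frac{p^2-1/4}{r^2}\Bigr)\zeta.$$
By \eqref{EqOlver}, the coefficient is $O(n^{1/3})$ for $0\le\delta\le n^{-1/6}$. Sturm comparison gives the first claim when $c_0$ is small.

Decreasing $c_0$ and using Lemmas \ref{LemBall} and \ref{LemMono}, we may assume that $\epsilon-\Lambda/r^2\ge cn^{-2/3}$ and $g\ge1/2$ for $\delta\le L$. Integration of \eqref{EqODE} gives
$$\zeta(r)^2g'(r)=\int_r^R\Bigl(\epsilon-\frac\Lambda{s^2}\Bigr)g(s)\,\zeta(s)^2\,ds.$$
Thus $g'\ge cn^{-2/3}\delta$, and $h\ge1-g\ge cn^{-2/3}\delta^2$.
\end{proof}

Since $h$ is decreasing, $h\ge c/n$ for all $r\le R-L/2$. Also $(n-1)/r^2\ge c$ in $S_1$. Therefore \eqref{EqSplit} yields
\begin{equation}\label{EqBulk}
\int_{r<R-L/2}v^2\,dx+\int_{r>R}v^2\,dx\le CnF.
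\end{equation}
On almost every ray, regard $f=v/z$ as a function of $\delta$. Integrate the inequality $(\delta^3f^2)'\ge2\delta^2f^2-\delta^4f'^2$ from a small positive number to $\delta_1$, and average over $\delta_1\in[L/2,L]$. This gives the Hardy inequality
$$\int_0^{L/2}\delta^2f^2\,d\delta\le C\int_0^L\delta^4f'^2\,d\delta+C\int_{L/2}^L\delta^2f^2\,d\delta.$$
Now integrate over the directions and use Fact \ref{FactLayer}, \eqref{EqSplit} and \eqref{EqBulk}. The result is
$$\int_{R-L/2<r<R}v^2\,dx\le Cn^{2/3}F+CnF.$$
Together with \eqref{EqBulk}, this proves $\|v\|^2\le CnF$. \qed

\section{Moments of the ground state}\label{SecMoments}

We begin with a general ground state that satisfies $\E x=0$ and (P) with some $\Pi\ge1$. Let $K(\theta)=\log\E e^{\theta\cdot x}$, and let $\kappa_m$ be the $m$-th derivative tensor of $K$ at the origin. Thus $\kappa_1=0$, and $\kappa_2$ is the covariance matrix. The Appell polynomials $P_T$ depend linearly on the symmetric tensor $T$ and are defined by
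\begin{equation}\label{EqAppell}
e^{\theta\cdot x-K(\theta)}=\sum_{m\ge0}\frac1{m!}\,P_{\theta^{\otimes m}}(x).
\end{equation}
Their algebra is classical \cite{GS}. The idea of estimating such polynomials by iterating a Poincar\'e inequality appears, for instance, in \cite{KS}.

For $T$ of order $m\ge1$, formula \eqref{EqAppell} gives $\E P_T=0$ and $\partial_kP_T=mP_{T_k}$, where $T_k$ is obtained by setting one index of $T$ equal to $k$. Induction with (P) yields
\begin{equation}\label{EqAppellNorm}
\E P_T^2\le\Pi^m(m!)^2\,|T|^2.
\end{equation}
Next, $\E[x\,e^{\theta\cdot x-K(\theta)}]=\nabla K(\theta)$, which says that $\E[x_kP_T]=\langle(\kappa_{m+1})_k,T\rangle$. Apply the Cauchy--Schwarz inequality and \eqref{EqAppellNorm} for each $k$, and sum over $k$. Since $\E r^2\le\Pi n$, we obtain
\begin{equation}\label{EqCumulant}
|\kappa_m|^2\le C\,\Pi^m\,n\qquad(m\ge2).
\end{equation}

\begin{proof}[Proof of Lemma \ref{LemMoments}]
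Now $\Pi=16$ and $\lambda_1=n/4$. By \eqref{EqScore},
$$\E|x-\alpha|^2=\E r^2-2n+n=\eta.$$
Hence $0\le\eta\le15n$. Also by \eqref{EqScore}, $\E[\alpha_kP_T]=m\,\E P_{T_k}$. This equals $T_k$ for $m=1$ and vanishes for $m\ge2$. Repeating the proof of \eqref{EqCumulant} with $x-\alpha$ in place of $x$, we get
$$|\kappa_2-I|^2\le C\eta,\qquad |\kappa_m|^2\le C\eta\quad(m\ge3).$$
The tensor $\E x^{\otimes i}$ is a sum of products of cumulants, indexed by the partitions of $i$ indices into blocks of size at least two. Each product has at most $\lfloor i/2\rfloor$ factors. The projection onto $\HH_i$ annihilates every product containing the factor $I$, so we may replace $\kappa_2$ by $\kappa_2-I$. Therefore
\begin{equation}\label{EqMi}
|M_i|^2\le C(1+\eta)^{\lfloor i/2\rfloor}.
\end{equation}

Multiply \eqref{EqAppell} by $e^{K(\theta)}$ and compare coefficients. For $T\in\HH_m$ this gives
$$T(x)=\sum_{i=0}^m\binom mi\,P_{T\ctr iM_i}(x).$$
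Here $\E x^{\otimes i}$ has been replaced by $M_i$, which is allowed because $T$ is traceless. By \eqref{EqAppellNorm},
$$\E T^2\le C\sum_{i=0}^m|T\ctr iM_i|^2.$$
This and \eqref{EqMi} prove \eqref{EqMom1}.

For orthonormal $T_1,\dots,T_b\in\HH_\ell$, Bessel's inequality gives $\sum_a|T_a\ctr iM_i|^2\le n^{\ell-i}|M_i|^2$. For $i\ge2$ the right side is at most $Cn^{\ell-2}(1+\eta)$, by \eqref{EqMi} and $\eta\le Cn$. The term $i=0$ contributes $b$, and the term $i=1$ vanishes. This proves \eqref{EqMom2}.
\end{proof}

\section{A lower bound for the first gap}\label{SecGap}

It remains to prove Lemma \ref{LemGap}. The reason it holds is that a small first gap would split $\Omega$ into two parts, each of which has many low eigenvalues.

Every bounded open set $D$ contains two disjoint open subsets whose first eigenvalues are at most $\lambda_2(D)$. Indeed, choose a second eigenfunction orthogonal to a nonnegative ground state. If it changes sign, take the sets where it is positive and where it is negative. Otherwise the two eigenfunctions are nonzero on disjoint sets, and we take those. Repeated splitting of this kind was used in \cite{AB94}.

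\begin{Fact}\label{FactCount}
If $\lambda_1(D)\le n/4+1/16$, then $D$ has more than $N/2$ eigenvalues below $\lambda_1(D)+\ell-1/8$.
\end{Fact}

\begin{proof}
Let $J=\lceil\ell\log_2n\rceil$ and $\Pi=16J$. Starting with $D$, split each set in two as long as its first gap is less than $1/\Pi$. If this can be done for $J$ full generations, we obtain at least $n^\ell$ disjoint subsets whose first eigenvalues are below $\lambda_1(D)+1/16$, and the claim follows. Otherwise we reach a set $D'\subset D$ with
$$\lambda_1(D')\le\lambda_1(D)+\frac1{16},\qquad \lambda_2(D')-\lambda_1(D')\ge\frac1\Pi.$$
Put $t=\ell-1/4$. By domain monotonicity, it suffices to find more than $N/2$ eigenvalues of $D'$ below $\lambda_1(D')+t+1/16$.

From now on $\E$ refers to the ground state of $D'$. Choose coordinates in which $\E x=0$ and $\kappa_2$ is diagonal, with entries $\sigma_k$. By \eqref{EqScore} we have $1=(\E[\alpha_kx_k])^2\le\sigma_k\,\E\alpha_k^2$. The numbers $y_k=1/\sigma_k$ therefore satisfy
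\begin{equation}\label{EqCR}
\sum_{k=1}^ny_k\le4\lambda_1(D')\le n+1.
\end{equation}

Let $m=\ell-1$ or $m=\ell$. From \eqref{EqAppell},
$$\E\bigl[e^{\theta\cdot x-K(\theta)}e^{\theta'\cdot x-K(\theta')}\bigr]=e^{K(\theta+\theta')-K(\theta)-K(\theta')}.$$
Hence, for $S$ and $T$ of order $m$, the form $\E[P_SP_T]$ is a sum of products of cumulants contracted with $S\otimes T$. The sum runs over the partitions of the $2m$ indices in which every block contains an index of $S$ and an index of $T$. The pairings contribute $m!\,\langle S,\kappa_2^{\otimes m}T\rangle$. Every other partition has at most $m-1$ blocks. By \eqref{EqCumulant}, these partitions contribute a form whose squared Hilbert--Schmidt norm is at most $C\Pi^{2m}n^{m-1}$.

The same error bound holds for
$$\E[\nabla P_S\cdot\nabla P_T]=m^2\sum_k\E[P_{S_k}P_{T_k}].$$
Here the order drops by one, and the sum over $k$ costs a factor $n$.

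Call a set $G$ of $m$ indices \emph{good} if $\sum_{k\in G}y_k\le t$. Each index in a good set has $\sigma_k\ge1/\ell$. Consider the Appell polynomials of the monomials $\prod_{k\in G}x_k$ with $G$ good. Their tensors are orthogonal and have norm $(m!)^{-1/2}$. On these polynomials, the form $\E|\nabla f|^2-(t+1/16)\E f^2$ is therefore the sum of a diagonal matrix with entries
$$\Bigl(\prod_{k\in G}\sigma_k\Bigr)\Bigl(\sum_{k\in G}y_k-t-\frac1{16}\Bigr)\le-\frac{\ell^{-\ell}}{16}$$
and a matrix of squared Hilbert--Schmidt norm at most $C\Pi^{2m}n^{m-1}$. By (G), the number of eigenvalues below $\lambda_1(D')+t+1/16$ is at least
\begin{equation}\label{EqGood}
\#\{\text{good sets of size }m\}-C(\log n)^{2\ell}\,n^{m-1}.
\end{equation}

We distinguish two cases. Suppose first that at least $n^{1-1/(2\ell)}$ indices satisfy $y_k\le t/\ell$. Then there are at least $cn^{\ell-1/2}$ good sets of size $m=\ell$, and \eqref{EqGood} exceeds $N$.

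Otherwise, $(1-o(1))n$ indices satisfy $y_k>t/\ell$. Take $m=\ell-1$, and choose $G$ uniformly among the sets of $m$ such indices. There are $(1+o(1))N$ choices. By \eqref{EqCR}, the positive quantity $\sum_{k\in G}(y_k-t/\ell)$ has mean at most
$$(\ell-1)\Bigl(\frac1{4\ell}+o(1)\Bigr)\le\frac14.$$
The set $G$ is good unless this quantity exceeds $t/\ell\ge7/8$. By Markov's inequality, a fraction of at least $5/7$ of the choices are good. Thus \eqref{EqGood} exceeds $N/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemGap}]
Suppose that $\lambda_2(\Omega)<\lambda_1(\Omega)+1/16$. Split $\Omega$ into two disjoint open subsets as above, and apply Fact \ref{FactCount} to each. Then $\Omega$ has more than $N$ eigenvalues below $\lambda_1(\Omega)+\ell-1/16$. For large $n$ this number is less than $\lambda_1(\Omega)+\epsilon$, by Lemma \ref{LemBall}. This contradicts \eqref{EqAssume}.
\end{proof}

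\end{document}
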